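\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Lewy's theorem for $p$-harmonic mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lewy proved in 1936 that an injective harmonic mapping of a plane
domain has non-vanishing Jacobian. We prove the same for the coupled,
degenerate system $\dv(|Du|^{p-2}Du)=0$ and every $1<p<\infty$. Thus
every planar $p$-harmonic homeomorphism is a real analytic
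diffeomorphism. The result comes with a lower bound for $|Du|$ whose
constant depends only on $p$. We also extend the
Rad\'o--Kneser--Choquet theorem for this system to arbitrary Jordan
domains, and show that $p$-harmonic homeomorphisms of the plane onto
itself are affine.
\end{abstract}
\maketitle

\section{Introduction and notation}

Let $1<p<\infty$ and let $\Omega\subset\C$ be a domain. A mapping
$u=u^1+iu^2\in W^{1,p}_{\rm loc}(\Omega,\C)$ is called
\emph{$p$-harmonic} if it is a weak solution of
\begin{equation}\label{pl}
\dv\bigl(|Du|^{p-2}\nabla u^j\bigr)=0,\qquad j=1,2,
\end{equation}
where $|Du|^2=|\nabla u^1|^2+|\nabla u^2|^2$. This is the
Euler--Lagrange system of the energy $\int|Du|^p$. For $p\ne2$ the two
equations are coupled, and they degenerate or become singular where
$Du=0$. We always use the continuous representative of $u$.

In complex notation,
$$|Du|^2=2\bigl(|u_z|^2+|u_{\bar z}|^2\bigr),\qquad
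J_u=|u_z|^2-|u_{\bar z}|^2,$$
where $J_u$ is the Jacobian. For real functions of $z=x+iy$ we write
$\{f,h\}=f_xh_y-f_yh_x$. If $f,h$ are smooth and
$\zeta\in C_c^\infty$, then
\begin{equation}\label{parts}
\int\zeta\,\{f,h\}=-\int f\,\{\zeta,h\}.
\end{equation}
This remains true when $h$ is multivalued with single-valued gradient.

The disc with centre $z$ and radius $r$ is $\D(z,r)$, and
$\D_r=\D(0,r)$. We put $d_\Omega(z)=\dist(z,\partial\Omega)$, with
$d_\C=\infty$. The H\"older seminorm on a set $U$ is denoted by
$[\,\cdot\,]_{\alpha,U}$. Unless stated otherwise, $C$ is a positive
constant that depends only on $p$ and may change from line to line.

We shall approximate \eqref{pl} by systems
\begin{equation}\label{gen}
\dv\bigl(\Lambda(|Du|)\nabla u^j\bigr)=0,\qquad j=1,2.
\end{equation}
Let $p_-=\min\{p,2\}$ and $p_+=\max\{p,2\}$. A smooth positive
function $\Lambda$ on $(0,\infty)$ is called \emph{admissible} if
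\begin{equation}\label{adm}
\Lambda(1)=1,\qquad
p_--2\le\frac{s\Lambda'(s)}{\Lambda(s)}\le p_+-2 .
\end{equation}
For example, $s^{p-2}$ is admissible. If
$\Phi(s)=\int_0^s\tau\Lambda(\tau)\,d\tau$, then integration of
\eqref{adm} gives
\begin{equation}\label{growth}
\begin{gathered}
\min\{s^{p_-},s^{p_+}\}\le s^2\Lambda(s)\le\max\{s^{p_-},s^{p_+}\},\\
p_-\Phi(s)\le s^2\Lambda(s)\le p_+\Phi(s).
\end{gathered}
\end{equation}

\section{Background and statement of the main result}

Three classical results underlie the theory of planar harmonic
mappings (see \cite{Du}). By Lewy's theorem \cite{Le}, an injective
harmonic mapping is a diffeomorphism. By the Rad\'o--Kneser--Choquet
theorem, the harmonic extension of a homeomorphism onto a convex curve
is injective. By the lemma of Heinz \cite{He}, a harmonic
homeomorphism of the unit disc onto itself that fixes the origin has
$|Du(0)|$ bounded below by an absolute constant.

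Lewy's theorem fails in higher dimensions \cite{Wo}. Recently Kalaj
and Zhu \cite{KZ} recovered it in $\mathbb R^3$ for harmonic mappings
of bounded distortion. Li, Liu and Ma \cite{LLM} proved a version for
the gradient of a scalar $p$-harmonic function in $\mathbb R^3$,
assuming that this gradient does not vanish. In the plane, the
Rad\'o--Kneser--Choquet theorem was extended to linear uniformly
elliptic equations in divergence form by Bauman, Marini and Nesi
\cite{BMN} and by Alessandrini and Nesi \cite{AN}. Alessandrini and
Sigalotti \cite{AS} treated pairs of \emph{uncoupled} scalar
$p$-Laplace equations. The scalar case is special, because the complex
gradient of a $p$-harmonic function is quasiregular \cite{Ma}.

The closest earlier work on the coupled system \eqref{pl} is that of
Iwaniec, Koski and Onninen \cite{IKO}. They found superharmonic
expressions involving $J_u$ and $|Du|$. From the resulting minimum
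principle they deduced a Rad\'o--Kneser--Choquet theorem for regular
boundary data. Adamowicz, J\"a\"askel\"ainen and Koski \cite{AJK}
carried this over to Riemannian surfaces.

A minimum principle transfers a lower bound from a curve to its
interior. It therefore needs a curve on which the mapping is already
known to be non-degenerate, and an arbitrary homeomorphism does not
come with one. The question is whether an injective solution of
\eqref{pl} can have a point where $Du=0$. Topological arguments alone
cannot decide this, as Example~\ref{ex} shows. We have found no answer
in the literature for any $p\neq2$. The following theorem gives the
answer for all $p$.

\begin{theorem}[The main theorem]\label{main}
Let $1<p<\infty$ and let $u$ be an injective $p$-harmonic mapping of a
domain $\Omega\subset\C$ onto $\Omega'\subset\C$. Then $u$ is real
analytic and $J_u\neq0$ everywhere in $\Omega$. Moreover
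\begin{equation}\label{heinz}
d_{\Omega'}(u(z))\le C\,|Du(z)|\,d_\Omega(z),\qquad z\in\Omega,
\end{equation}
where $C$ depends only on $p$.
\end{theorem}

No bound on the distortion and no assumption on the domains are made.
When $\Omega=\Omega'=\D_1$ and $z=u(z)=0$, inequality \eqref{heinz} is
the $p$-harmonic form of Heinz's lemma. The first assertion will be
deduced from the next theorem, in which neither the boundary nor the
boundary map has to be differentiable.

\begin{theorem}\label{rkc}
Let $G$ be a Jordan domain and let $Q$ be a bounded convex domain.
Suppose that $u\in C(\overline G)\cap W^{1,p_+}(G)$ is $p$-harmonic in
$G$ and maps $\partial G$ homeomorphically onto $\partial Q$. Then $u$
is a real analytic diffeomorphism of $G$ onto $Q$.
\end{theorem}

As in \cite{IKO,AJK}, we approximate \eqref{pl} by uniformly elliptic
systems. The new ingredient is a purely interior lower bound for the
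differential, uniform in the approximation, which replaces the minimum
principle.

\section{The proof of the main theorem}

The interior bound is Lemma~\ref{key}. It rests on the following
pointwise inequality. In the language of Pankka \cite{Pa}, the
inequality says that a weighted logarithm of $u_z$ and the second
dilatation of $u$ together form a quasiregular curve. The substitution
$\sqrt\lambda\,u_z$ is the usual one in the theory of generalized
analytic functions \cite{Ve}.

\begin{lemma}\label{point}
Let $\Lambda$ be admissible and let $u\in C^\infty(\Omega)$ solve
\eqref{gen}, with $J_u>0$ in $\Omega$. Put $\lambda=\Lambda(|Du|)$ and
\begin{gather*}
A=\sqrt\lambda\,u_z,\qquad B=\sqrt\lambda\,\overline{u_{\bar z}},\\
\ell=\log A=a+i\theta,\qquad \mu=B/A=\mu_1+i\mu_2,\qquad
E=|D\ell|^2+|D\mu|^2 .
\end{gather*}
Then there is a smooth real function $b$ on $\Omega$ with $|b|\le C$
and $|\nabla b|\le C\sqrt E$ such that
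\begin{equation}\label{curve}
E\le C\bigl(\{a,\theta\}+\{b,\mu_2\}\bigr).
\end{equation}
In addition,
\begin{equation}\label{second}
2|A|^2\le\lambda|Du|^2\le4|A|^2,\qquad |D^2u|\le C|Du|\sqrt E .
\end{equation}
\end{lemma}

\begin{proof}
Since $J_u>0$, we have $A\ne0$ and $t:=|\mu|<1$. The function $\theta$
may be multivalued, but only its gradient will be used. Let
$$\varphi=\tfrac12\log\bigl(|A|^2+|B|^2\bigr)
=a+\tfrac12\log(1+|\mu|^2).$$
Then $\lambda|Du|^2=2e^{2\varphi}$. If $\iota$ is the value of
$s\Lambda'(s)/\Lambda(s)$ at $s=|Du|$, it follows that
\begin{equation}\label{cdef}
\tfrac12\nabla\log\lambda=c\,\nabla\varphi,\qquad
c=\frac{\iota}{2+\iota},\qquad |c|\le c_0:=\frac{|p-2|}{p}<1 .
\end{equation}
This and the formulas $u_z=\lambda^{-1/2}A$ and
$\overline{u_{\bar z}}=\mu u_z$ give \eqref{second}.

The system \eqref{gen} reads
$2\lambda u_{z\bar z}+\lambda_{\bar z}u_z+\lambda_zu_{\bar z}=0$, and
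$\bar u$ satisfies the same equation. By \eqref{cdef},
$$A_{\bar z}=-c\,\varphi_z\overline B,\qquad
B_{\bar z}=-c\,\varphi_z\overline A .$$
Hence $\ell_{\bar z}=-c\varphi_z\overline B/A$ and
$\mu_{\bar z}=-c\varphi_z(|A|^2-|B|^2)/A^2$, so that
\begin{equation}\label{dbar}
|\ell_{\bar z}|=|c|\,t\,|\varphi_z|,\qquad
|\mu_{\bar z}|=|c|\,(1-t^2)\,|\varphi_z| .
\end{equation}
Differentiating $\varphi$ we get
$$2(1+t^2)\varphi_z=(1+t^2)\bigl(\ell_z+\overline{\ell_{\bar z}}\bigr)
+\bar\mu\mu_z+\mu\overline{\mu_{\bar z}} .$$
By \eqref{dbar}, the two terms containing $\bar z$-derivatives have
total modulus at most $2|c|t|\varphi_z|\le(1+t^2)|\varphi_z|$.
Therefore
\begin{equation}\label{phiz}
(1+t^2)|\varphi_z|\le(1+t^2)|\ell_z|+t|\mu_z| .
\end{equation}

Put $\delta=(1-c_0^2)/2$ and
$$g=g(\mu)=\frac{t^2+\delta}{1-t^4+\delta},\qquad
X=|\ell_z|^2+g|\mu_z|^2,\qquad Y=|\ell_{\bar z}|^2+g|\mu_{\bar z}|^2 .$$
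The function $g$ is smooth and positive on the closed unit disc. From
\eqref{dbar}, \eqref{phiz} and the Cauchy--Schwarz inequality,
$$(1+t^2)^2\,Y\le c_0^2\bigl(t^2+g(1-t^2)^2\bigr)
\Bigl((1+t^2)^2+\frac{t^2}{g}\Bigr)X .$$
The product of the two brackets equals
$2t^2(1+t^4)+g(1-t^4)^2+t^4/g$. By the choice of $g$,
$$g(1-t^4)^2\le(t^2+\delta)(1-t^4),\qquad
t^4/g\le t^2(1-t^4+\delta).$$
So the product is at most $4t^2+2\delta\le(1+2\delta)(1+t^2)^2$. Thus
$$Y\le\kappa X,\qquad \kappa=c_0^2(1+2\delta)=1-(1-c_0^2)^2<1,$$
and consequently
$$E\le C(X+Y)\le C(X-Y)
=C\bigl(\{a,\theta\}+g(\mu)\{\mu_1,\mu_2\}\bigr).$$
Finally, let $b=\int_0^{\mu_1}g(s+i\mu_2)\,ds$. Then $|b|\le C$,
$|\nabla b|\le C|D\mu|$ and $\{b,\mu_2\}=g(\mu)\{\mu_1,\mu_2\}$.
\end{proof}

The first step of the next proof adapts Moser's logarithmic estimate
\cite{Mo}. The term $\{b,\mu_2\}$ produces an error that is quadratic
in the gradient. We absorb it by composing with a function that
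depends on a large parameter. This is a standard device; for its use
with quasiconformal harmonic mappings see \cite{Ka}.

\begin{lemma}\label{key}
Let $\Lambda$ and $u$ be as in Lemma~\ref{point}, let
$U\Subset\Omega$ be open, and let $M\ge1$. Assume that
\begin{equation}\label{hyp}
\int_\Omega\lambda|Du|^2\le M,\qquad
\bigl|\{z\in U:|Du(z)|\ge1/M\}\bigr|\ge1/M .
\end{equation}
Then
$$1/C_*\le|Du|\le C_*\ \text{ in }U,\qquad [Du]_{\alpha,U}\le C_* .$$
Here $\alpha=\alpha(p)>0$, and $C_*$ depends only on $p$, $M$, $U$ and
$\Omega$. In particular $C_*$ does not depend on $\Lambda$.
\end{lemma}

\begin{proof}
Enlarging $U$ preserves \eqref{hyp}. So we may assume that $U$ is a
smoothly bounded domain, and it suffices to prove the estimates on
compact subsets of $U$. Below, $C_*$ may also depend on the compact
subset.

\emph{Step 1: a bound for $a$ in $L^2(U)$.} For $L\ge1$ let
$$\chi(s)=\int_{-\infty}^s\frac{d\tau}{L^2+\tau^2},\qquad
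\text{so that}\qquad |\chi''|\le\chi'/L .$$
Take $\eta\in C_c^\infty(\Omega)$ with $\eta\ge0$ and $\eta=1$ on $U$.
By \eqref{parts},
\begin{align*}
\int\eta^2\chi'(a)\{a,\theta\}&=-\int\chi(a)\{\eta^2,\theta\},\\
\int\eta^2\chi'(a)\{b,\mu_2\}&=-\int b\,\{\eta^2\chi'(a),\mu_2\}.
\end{align*}
Since $|b|\le C$, inequality \eqref{curve} gives
$$\int\eta^2\chi'(a)E\le
C_1\int\eta|\nabla\eta|\bigl(\chi(a)+\chi'(a)\bigr)\sqrt E
+\frac{C_1}{L}\int\eta^2\chi'(a)E ,$$
where $C_1=C_1(p)\ge1$ does not depend on $L$. Fix $L=2C_1$ and absorb
the last term. We have $(\chi+\chi')^2/\chi'\le C(1+s_+^2)$, because
$\chi$ is bounded and $\chi(s)=O(1/|s|)$ as $s\to-\infty$. Also
$a_+\le|A|$. By Young's inequality, \eqref{second} and \eqref{hyp},
$$\int_U\frac{E}{L^2+a^2}\le C\int|\nabla\eta|^2\bigl(1+|A|^2\bigr)
\le C_* .$$
Hence $f=\log(L^2+a^2)$ satisfies $\int_U|\nabla f|^2\le C_*$.

By \eqref{growth} and \eqref{second}, we have $a\ge-C_*$ on the set
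appearing in \eqref{hyp}. By Chebyshev's inequality, $a\le C_*$
outside a set of measure $1/(2M)$. So $|f|\le C_*$ on a subset of $U$
of measure at least $1/(2M)$. Poincar\'e's inequality yields
$\|f\|_{W^{1,2}(U)}\le C_*$. Trudinger's exponential embedding
\cite[Chapter~7]{GT} now gives
\begin{equation}\label{L2}
\int_Ua^2\le\int_Ue^f\le C_* .
\end{equation}

\emph{Step 2: decay of the energy.} Let $\eta\in C_c^\infty(U)$ and
$a_0,b_0\in\mathbb R$. From \eqref{curve}, \eqref{parts} and Young's
inequality,
\begin{equation}\label{cacc}
\int\eta^2E\le C\int|\nabla\eta|^2\bigl(|a-a_0|^2+|b-b_0|^2\bigr).
\end{equation}
With $a_0=b_0=0$, this and \eqref{L2} bound $\int E$ on compact
subsets of $U$.

Next let $\D(z,2r)\subset U$. Take a standard cut-off function $\eta$
for the discs $\D(z,r)\subset\D(z,2r)$, and let $a_0,b_0$ be the means
of $a,b$ over the annulus between them. Then \eqref{cacc} and
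Poincar\'e's inequality give
$$\int_{\D(z,r)}E\le C\int_{\D(z,2r)\setminus\D(z,r)}E .$$
Adding $C\int_{\D(z,r)}E$ to both sides and iterating, we obtain
\begin{equation}\label{decay}
\int_{\D(z,r)}E\le C_*r^{2\alpha}
\end{equation}
for $z$ in a compact subset of $U$ and small $r$, with
$\alpha=\alpha(p)\in(0,1)$.

\emph{Step 3: conclusion.} By \eqref{decay} and Morrey's Dirichlet
growth theorem, $a$ has bounded $\alpha$-H\"older seminorm on compact
subsets of $U$. Together with \eqref{L2} this gives $|a|\le C_*$
there. By \eqref{second} and \eqref{growth}, $1/C_*\le|Du|\le C_*$.
Then $|D^2u|^2\le C_*E$, and a second application of Morrey's theorem
bounds the H\"older seminorm of $Du$.
\end{proof}

We now recall three known results.

\begin{proposition}[\cite{Uh,To,AF}]\label{reg}
A $p$-harmonic mapping belongs to $C^{1,\beta}_{\rm loc}$ for some
$\beta=\beta(p)>0$. If $\D(z,4r)\subset\Omega$, then
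$$\sup_{\D(z,2r)}|Du|+r^\beta[Du]_{\beta,\D(z,2r)}\le
\frac Cr\osc_{\D(z,4r)}u .$$
On the open set $\{Du\ne0\}$ the mapping is real analytic
\textup{\cite{Mor}}.
\end{proposition}

\begin{proposition}[Morrey \cite{Mor}]\label{morrey}
Let $F$ be a smooth function on $2\times2$ matrices whose Hessian lies
between two positive multiples of the identity. Then the $W^{1,2}$
minimizers of $\int F(Dv)$ on a plane domain are smooth in the
interior.
\end{proposition}

\begin{proposition}[\cite{LSW}]\label{lsw}
Let $G$ be a Jordan domain and let $\lambda$ be measurable and bounded
between two positive constants. Let
$h_0\in C(\overline G)\cap W^{1,2}(G)$, and let
$h\in h_0+W^{1,2}_0(G)$ solve $\dv(\lambda\nabla h)=0$. Then
$h\in C(\overline G)$ and $h=h_0$ on $\partial G$.
\end{proposition}

The next lemma is Kneser's argument, in the form used in
\cite{BMN,AN}. We include the proof because our coefficient is not
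assumed to be controlled near the boundary.

\begin{lemma}\label{kneser}
Let $G$ and $Q$ be as in Theorem~\ref{rkc}, and let
$\lambda\in C^\infty(G)$ be positive. Suppose that
$u\in C^\infty(G)\cap C(\overline G)$ satisfies
$\dv(\lambda\nabla u^j)=0$ for $j=1,2$ and maps $\partial G$
homeomorphically onto $\partial Q$. Then $u$ is a diffeomorphism of
$G$ onto $Q$.
\end{lemma}

\begin{proof}
The strong maximum principle, applied to linear combinations of $u^1$
and $u^2$, gives $u(G)\subset Q$. Suppose that $J_u(z_0)=0$. Then for
some unit vector $e$, the non-constant solution
$h=\langle e,u-u(z_0)\rangle$ has a critical point at $z_0$. By the
Hartman--Wintner theorem \cite{HW}, a neighbourhood of $z_0$ is
divided into at least four sectors in which $h$ has alternating signs.

A line through $u(z_0)\in Q$ meets $\partial Q$ in exactly two points.
So $h$ is positive on one open arc of $\partial G$, negative on
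another, and zero at their two endpoints. By the maximum principle,
every component of $G\cap\{h>0\}$ has a boundary point on the first
arc. As $\overline G$ is homeomorphic to a closed disc and $h$ is
continuous, there is only one such component. In the same way
$G\cap\{h<0\}$ is connected.

Join two different positive sectors by an arc in $\{h>0\}$ and close
it up through $z_0$. The resulting Jordan curve separates two negative
sectors, which is a contradiction. Hence $u:G\to Q$ is a local
diffeomorphism. It is proper, so it is a covering map, and $Q$ is
simply connected.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{rkc}]
For $0<\varepsilon<1$ let
$$\Lambda_\varepsilon(s)=
\Bigl(\frac{s^2+\varepsilon^2}{1+\varepsilon^2s^2}\Bigr)^{(p-2)/2},
\qquad
\Phi_\varepsilon(s)=\int_0^s\tau\Lambda_\varepsilon(\tau)\,d\tau .$$
We have $\Lambda_\varepsilon(1)=1$ and
$$\frac{s\Lambda_\varepsilon'(s)}{\Lambda_\varepsilon(s)}
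=(p-2)\,\frac{(1-\varepsilon^4)s^2}
{(s^2+\varepsilon^2)(1+\varepsilon^2s^2)},$$
so $\Lambda_\varepsilon$ is admissible. It also lies between
$\varepsilon^{|p-2|}$ and $\varepsilon^{-|p-2|}$. Hence
$F(\xi)=\Phi_\varepsilon(|\xi|)$ satisfies the hypothesis of
Proposition~\ref{morrey}.

Let $u_\varepsilon$ minimize $\int_G\Phi_\varepsilon(|Dv|)$ in the
class $u+W^{1,2}_0(G)$. By Propositions~\ref{morrey} and \ref{lsw},
$u_\varepsilon$ is smooth in $G$, continuous on $\overline G$, and
equal to $u$ on $\partial G$. By Lemma~\ref{kneser},
$J_{u_\varepsilon}$ does not vanish. We let $\varepsilon\to0$ along a
sequence. After passing to a subsequence and reflecting the target if
necessary, we may assume that $J_{u_\varepsilon}>0$.

\emph{Convergence.} Since $u\in W^{1,p_+}(G)$, \eqref{growth} and
dominated convergence give
\begin{equation}\label{energy}
\int_G\Phi_\varepsilon(|Du_\varepsilon|)\le
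\int_G\Phi_\varepsilon(|Du|)\longrightarrow\frac1p\int_G|Du|^p .
\end{equation}
By \eqref{growth} again, a subsequence of $u_\varepsilon$ converges
weakly in $W^{1,p_-}(G)$ to some $\tilde u\in u+W_0^{1,p_-}(G)$.

Fix $T>0$. Let $\Phi^T_\varepsilon$ and $\Phi^T$ agree with
$\Phi_\varepsilon(s)$ and $s^p/p$ on $[0,T]$ and continue along their
tangent lines for $s>T$. Then $\Phi_\varepsilon^T\le\Phi_\varepsilon$,
and $|\Phi^T_\varepsilon(s)-\Phi^T(s)|\le o(1)(1+s)$ as
$\varepsilon\to0$. Weak lower semicontinuity and \eqref{energy} give
$\int_G\Phi^T(|D\tilde u|)\le\frac1p\int_G|Du|^p$. Letting
$T\to\infty$, we get
$$\int_G|D\tilde u|^p\le\int_G|Du|^p .$$

We claim that $\tilde u-u\in W^{1,p}_0(G)$. For $p\le2$ this is
already known. For $p>2$, the extension of $\tilde u-u$ by zero
belongs to $W^{1,p}(\C)$, so it is continuous. It vanishes on
$\C\setminus\overline G$, and hence on the Jordan curve $\partial G$.
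This proves the claim. Since $u$ is the unique minimizer of the
$p$-energy in $u+W_0^{1,p}(G)$, we conclude that $\tilde u=u$.

\emph{Non-degeneracy.} Let $U\Subset G$ be any open set on which $Du$
is not identically zero. By weak convergence,
$\liminf\int_U|Du_\varepsilon|>0$. The functions $|Du_\varepsilon|$
are bounded in $L^{p_-}$ and $p_->1$. So the second condition in
\eqref{hyp} holds for small $\varepsilon$, with $M$ independent of
$\varepsilon$. The first condition follows from \eqref{energy} and
\eqref{growth}.

By Lemma~\ref{key} and the Arzel\`a--Ascoli theorem,
$Du_\varepsilon\to Du$ uniformly on $U$, and $|Du|\ge1/C_*$ there.
Such sets $U$ exhaust $G$, because $u$ is not constant. Hence
$Du\ne0$ in $G$. By Proposition~\ref{reg}, $u$ is real analytic and
$\lambda=|Du|^{p-2}$ is smooth and positive. Lemma~\ref{kneser},
applied to $u$ itself, finishes the proof.
\end{proof}

For the quantitative part of the main theorem we need one more lemma.
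Its proof is a version of the classical length--area method.

\begin{lemma}\label{koebe}
Let $G$ be a Jordan domain and $z_0\in G$. Let $u$ be $p$-harmonic in
a neighbourhood of $\overline G$, and suppose that it maps
$\overline G$ homeomorphically onto $\overline{\D(u(z_0),\rho)}$. Put
$d=d_G(z_0)$ and $m=\sup_{\D(z_0,d/8)}|Du|$. Then
$$\rho\le Cdm\qquad\text{and}\qquad m\le C|Du(z_0)| .$$
\end{lemma}

\begin{proof}
By Theorem~\ref{rkc}, $u$ is a real analytic diffeomorphism on $G$.
The system \eqref{pl} and both claims are invariant under similarities
of the source and of the target. So we may assume that
$z_0=u(z_0)=0$, $d=8$, $m=1$ and $J_u>0$.

Let $\lambda=|Du|^{p-2}$. Since $G$ is simply connected, there are
functions $v^1,v^2$ on $G$ with
$$\nabla v^j=\lambda\,(-u^j_y,u^j_x),\qquad v^j(0)=0 .$$
The mapping $v=(v^1,v^2)$ satisfies $|Dv|=|Du|^{p-1}$. Each non-empty
level set of $u^j$ in $G$ is the preimage of a chord. It is therefore
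a connected regular curve, and $v^j$ is strictly monotone along it.
Thus the mapping $(u^j,v^j)$ is injective, and its Jacobian is
$\lambda|\nabla u^j|^2$.

Put $N=\max\{|u|,|v|^{1/(p-1)}\}$. The mapping $(u^j,v^j)$ sends
$\{N\le s\}$ into a rectangle of area $4s^p$. Summing over $j$, we
obtain
\begin{equation}\label{area}
\int_{\{N\le s\}}|Du|^p\le8s^p,\qquad s>0 .
\end{equation}

Suppose that $\rho>1$, and let $0<T<\log\rho$. Define
$w=\min\{\log^+N,T\}$ in $G$ and $w=T$ outside $G$. Since $|u|=\rho$
on $\partial G$, we have $w=T$ near $\partial G$. So $w$ is Lipschitz
in $\C$. Also $w=0$ on $\D_1$, because $m=1$.

Almost everywhere, $\nabla w$ vanishes outside $\{1<N<e^T\}$. On that
set,
$$|\nabla w|\le\max\Bigl\{\frac{|Du|}{N},\
\frac1{p-1}\Bigl(\frac{|Du|}{N}\Bigr)^{p-1}\Bigr\}.$$
Let $q=\min\{p,p/(p-1)\}>1$. Then
$|\nabla w|^q\le C(1+|Du|^p/N^p)$ there. Applying \eqref{area} on each
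of the sets $\{e^k<N\le e^{k+1}\}$, where $0\le k\le T$, we get
$$\int_{\D_{16}}|\nabla w|^q\le C(1+T).$$
As $w=0$ on $\D_1$, Poincar\'e's inequality gives
$\|w\|_{W^{1,1}(\D_{16})}\le C(1+T)^{1/q}$.

The set $\C\setminus G$ is connected and unbounded, and it contains a
point of modulus $8$. So it meets every circle $|z|=r$ with $8<r<16$.
On each such circle,
$$T=\max_{|z|=r}w\le\int_{|z|=r}\bigl(w+|\nabla w|\bigr)\,|dz| .$$
Integration in $r$ yields $8T\le C(1+T)^{1/q}$. Since $q>1$, it
follows that $T\le C$. Hence $\rho\le C$, which is the first claim.

Now $|u|\le C$ on $\D_8$. By Proposition~\ref{reg},
$$\sup_{\D_4}|Du|+[Du]_{\beta,\D_4}\le C.$$
Since $m=1$, it follows that $|Du|\ge1/2$ on a subset of $\D_2$ of
measure at least $1/C$. Apply Lemma~\ref{key} with
$\Lambda(s)=s^{p-2}$, $\Omega=\D_4$ and $U=\D_2$. It gives
$|Du(0)|\ge1/C$, which is the second claim.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
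By invariance of domain, $\Omega'$ is open and $u:\Omega\to\Omega'$ is
a homeomorphism. Fix $z\in\Omega$ and $0<\rho<d_{\Omega'}(u(z))$. Then
$$G=u^{-1}\bigl(\D(u(z),\rho)\bigr)$$
is a Jordan domain with compact closure in $\Omega$. By
Proposition~\ref{reg}, $u$ is of class $C^1$ near $\overline G$, so
Theorem~\ref{rkc} applies. Thus $u$ is real analytic near $z$, and
$J_u(z)\ne0$. Lemma~\ref{koebe} gives
$$\rho\le C|Du(z)|\,d_G(z)\le C|Du(z)|\,d_\Omega(z).$$
Letting $\rho\to d_{\Omega'}(u(z))$, we obtain \eqref{heinz}.
\end{proof}

For $p=2$ the first corollary below is classical (see \cite{Du}), and
the second is due to Manojlovi\'c \cite{Man}.

\begin{corollary}\label{liou}
Let $u$ be a $p$-harmonic homeomorphism of a domain $\Omega$ onto
$\C$. Then $\Omega=\C$ and $u$ is affine.
\end{corollary}

\begin{proof}
By \eqref{heinz}, $d_\Omega=\infty$, so $\Omega=\C$. Apply
Lemma~\ref{koebe} to $G=u^{-1}(\D(u(0),\rho))$ and let
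$\rho\to\infty$. Then $d_G(0)\to\infty$, and we obtain
$\sup_\C|Du|\le C|Du(0)|$. Letting $r\to\infty$ in
Proposition~\ref{reg} shows that $Du$ is constant.
\end{proof}

\begin{corollary}\label{qh}
Let $u$ be a $K$-quasiconformal $p$-harmonic mapping between proper
subdomains $\Omega$ and $\Omega'$ of $\C$. Then $u$ is bi-Lipschitz
with respect to the quasihyperbolic metrics $|dz|/d_\Omega$ and
$|dz|/d_{\Omega'}$, with a constant depending only on $p$ and $K$.
\end{corollary}

\begin{proof}
By \cite{GO}, there is $\vartheta=\vartheta(K)\in(0,1)$ such that $u$
maps $\D(z,\vartheta d_\Omega(z))$ into $\D(u(z),d_{\Omega'}(u(z)))$.
Proposition~\ref{reg} and \eqref{heinz} then show that $|Du(z)|$ is
comparable to $d_{\Omega'}(u(z))/d_\Omega(z)$. By quasiconformality,
both singular values of $Du(z)$ are comparable to $|Du(z)|$.
Integration along curves gives the assertion.
\end{proof}

\begin{example}\label{ex}
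Let $\gamma>1$ and $u(z)=|z|^{\gamma-1}z$. This is a $C^1$
homeomorphism of the plane with $Du(0)=0$. In polar coordinates one
checks that, for $z\neq0$,
$$\dv\bigl(|z|^\sigma\nabla u^j\bigr)=0,\qquad
\sigma=\frac1\gamma-\gamma .$$
The flux is $O(|z|^{1/\gamma-1})$, so the equation holds weakly across
the origin. Thus Lewy's theorem fails for linear equations whose
weight is singular at a single point, even if $|\sigma|$ is
arbitrarily small. Moreover, $|z|^\sigma$ is a constant multiple of
$|Du|^{p-2}$ for $p=1-1/\gamma$. So for every $0<p<1$ the system
\eqref{pl} has a homeomorphic $C^1$ solution with a critical point. In
our proof, the condition $p>1$ enters Lemma~\ref{point} as the
inequality $c_0<1$.
\end{example}

\subsection{Remarks}
The first assertion of Theorem~\ref{main} is local, so it holds for
all locally injective $p$-harmonic mappings. Our method does not give
the best constant in \eqref{heinz}. For $p<2$, Theorem~\ref{rkc}
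assumes $u\in W^{1,2}(G)$, and we have not proved it under the weaker
assumption $u\in W^{1,p}(G)$. This restriction plays no role in
Theorem~\ref{main}. We also do not know whether an injective
$p$-harmonic mapping of $\C$ must be onto. If so, it would be affine
by Corollary~\ref{liou}.

\begin{thebibliography}{99}
\bibitem{AF} E. Acerbi, N. Fusco: \emph{Regularity for minimizers of
non-quadratic functionals: the case $1<p<2$}, J. Math. Anal. Appl. 140
(1989), 115--135.
\bibitem{AJK} T. Adamowicz, J. J\"a\"askel\"ainen, A. Koski: \emph{The
Rad\'o--Kneser--Choquet theorem for $p$-harmonic mappings between
Riemannian surfaces}, Rev. Mat. Iberoam. 36 (2020), 1779--1834.
\bibitem{AN} G. Alessandrini, V. Nesi: \emph{Univalent
$\sigma$-harmonic mappings}, Arch. Ration. Mech. Anal. 158 (2001),
155--171.
\bibitem{AS} G. Alessandrini, M. Sigalotti: \emph{Geometric properties
of solutions to the anisotropic $p$-Laplace equation in dimension
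two}, Ann. Acad. Sci. Fenn. Math. 26 (2001), 249--266.
\bibitem{BMN} P. Bauman, A. Marini, V. Nesi: \emph{Univalent solutions
of an elliptic system of partial differential equations arising in
homogenization}, Indiana Univ. Math. J. 50 (2001), 747--757.
\bibitem{Du} P. Duren: \emph{Harmonic Mappings in the Plane},
Cambridge University Press, 2004.
\bibitem{GO} F. W. Gehring, B. G. Osgood: \emph{Uniform domains and
the quasi-hyperbolic metric}, J. Analyse Math. 36 (1979), 50--74.
\bibitem{GT} D. Gilbarg, N. S. Trudinger: \emph{Elliptic Partial
Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{HW} P. Hartman, A. Wintner: \emph{On the local behavior of
solutions of non-parabolic partial differential equations}, Amer. J.
Math. 75 (1953), 449--476.
\bibitem{He} E. Heinz: \emph{\"Uber die L\"osungen der
Minimalfl\"achengleichung}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys.
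Kl. (1952), 51--56.
\bibitem{IKO} T. Iwaniec, A. Koski, J. Onninen: \emph{Isotropic
$p$-harmonic systems in 2D: Jacobian estimates and univalent
solutions}, Rev. Mat. Iberoam. 32 (2016), 57--77.
\bibitem{Ka} D. Kalaj: \emph{Lipschitz spaces and harmonic mappings},
Ann. Acad. Sci. Fenn. Math. 34 (2009), 475--485.
\bibitem{KZ} D. Kalaj, J.-F. Zhu: \emph{A Lewy theorem for harmonic
quasiregular mappings in three-space}, arXiv:2607.04720.
\bibitem{Le} H. Lewy: \emph{On the non-vanishing of the Jacobian in
certain one-to-one mappings}, Bull. Amer. Math. Soc. 42 (1936),
689--692.
\bibitem{LLM} J. Li, Y. Liu, X.-N. Ma: \emph{A local Lewy theorem for
$p$-harmonic function with non-zero gradient in $\mathbb R^3$},
arXiv:2608.08810.
\bibitem{LSW} W. Littman, G. Stampacchia, H. F. Weinberger:
\emph{Regular points for elliptic equations with discontinuous
coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 43--77.
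\bibitem{Ma} J. J. Manfredi: \emph{$p$-harmonic functions in the
plane}, Proc. Amer. Math. Soc. 103 (1988), 473--479.
\bibitem{Man} V. Manojlovi\'c: \emph{Bi-Lipschicity of quasiconformal
harmonic mappings in the plane}, Filomat 23 (2009), 85--89.
\bibitem{Mor} C. B. Morrey: \emph{Multiple Integrals in the Calculus
of Variations}, Springer, 1966.
\bibitem{Mo} J. Moser: \emph{On Harnack's theorem for elliptic
differential equations}, Comm. Pure Appl. Math. 14 (1961), 577--591.
\bibitem{Pa} P. Pankka: \emph{Quasiregular curves}, Ann. Acad. Sci.
Fenn. Math. 45 (2020), 975--990.
\bibitem{To} P. Tolksdorf: \emph{Everywhere-regularity for some
quasilinear systems with a lack of ellipticity}, Ann. Mat. Pura Appl.
134 (1983), 241--266.
\bibitem{Uh} K. Uhlenbeck: \emph{Regularity for a class of non-linear
elliptic systems}, Acta Math. 138 (1977), 219--240.
\bibitem{Ve} I. N. Vekua: \emph{Generalized Analytic Functions},
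Pergamon Press, 1962.
\bibitem{Wo} J. C. Wood: \emph{Lewy's theorem fails in higher
dimensions}, Math. Scand. 69 (1991), 166.
\end{thebibliography}
\end{document}
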